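\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title[Fronts under a lower Ricci bound]{Location of reaction-diffusion and porous medium fronts under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spreading solutions of
\[
u_t=\Delta u^m+f(u),\qquad m\ge1,
\]
on a complete Riemannian manifold whose Ricci curvature is nonnegative or, more generally, at least $-K_0(1+d(o,x))^{-\gamma}$ with $\gamma>3/2$. For $m>1$ the reaction may be monostable (in particular of Fisher-KPP type), bistable or of ignition type. For $m=1$ it may be bistable, of ignition type or pushed monostable. The one-dimensional wavefront determines a speed $c$ and an explicit number $\lambda>0$. We prove that all level sets of $u(\cdot,t)$, and the free boundary when $m>1$, lie in the region
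\[
\Big|\frac1\lambda\log\int_{\{d(\cdot,S)<1\}}G(x,y)\,dy+ct\Big|\le C,
\]
where $G$ is the Green function of $\lambda^2-\Delta$ and $S$ is the initial support, which need not be bounded. No symmetry, sectional curvature bound or non-collapsing is assumed. It follows that volume growth forces a delay of the front. Under nonnegative Ricci curvature and Euclidean volume growth, the Euclidean logarithmic delay holds in the mean up to a bounded error. An example shows that the formula fails for $\gamma=1$.
\end{abstract}

\maketitle

\noindent 2020 \textit{Mathematics Subject Classification.} 35K57, 35K65, 35B40, 58J35.

\section{Introduction}

This paper locates, up to a bounded error, the fronts of solutions to
\begin{equation}\label{main}
u_t=\Delta u^m+f(u)\quad\text{in }M\times\R_+,\qquad u(\cdot,0)=u_0\quad\text{in }M.
\end{equation}
Here $m\ge1$, and $M$ is a complete, connected, noncompact Riemannian manifold of dimension $N\ge2$. The datum $u_0\not\equiv0$ is continuous with values in $[0,1]$, and
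\[
f\in C^1([0,1]),\qquad f(0)=f(1)=0,\qquad f'(1)<0 .
\]
We write $S=\operatorname{supp}u_0$ and $r(x)=d(x,S)$. Our only geometric hypothesis is that, for some $o\in M$, $K_0\ge0$ and $\gamma>3/2$,
\begin{equation}\label{R}\tag{R}
\Ric_x\ge-K_0\,(1+d(o,x))^{-\gamma}\quad\text{for all }x\in M.
\end{equation}
Without loss of generality $o\in S$ and $\gamma\le2$.

For $m=1$, problem \eqref{main} is the standard model of invasion and flame propagation \cite{AW}. For $m>1$ it describes populations that disperse in response to crowding \cite{GM}, and the occupied region $\{u>0\}$ has a free boundary.

By \emph{the solution} we mean the minimal nonnegative weak solution, that is, the increasing limit of the solutions of Dirichlet problems on an exhaustion of $M$. It is continuous, takes values in $[0,1]$, is classical where positive, and obeys the comparison principle with weak sub- and supersolutions in bounded cylinders; see \cite{DiB,Vaz}. It is also the increasing limit of the solutions with compactly supported data increasing to $u_0$.

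The reaction enters through a one-dimensional \emph{wavefront} $\Phi(x-ct)$. We assume the following.
\begin{itemize}
\item[(W)] There are $c>0$ and a continuous weak solution of $(\Phi^m)''+c\Phi'+f(\Phi)=0$ in $\R$ with $\Phi(-\infty)=1$, $\Phi(+\infty)=0$, and $\Phi'<0$ where $\Phi>0$. If $m>1$, then $\{\Phi>0\}=(-\infty,0)$. If $m=1$, then $c^2>4f'(0)$ and $\Phi'/\Phi\to-\frac12\big(c+\sqrt{c^2-4f'(0)}\big)$ at $+\infty$.
\end{itemize}
For $m>1$ this holds, with the minimal speed, for all monostable and ignition reactions, and for bistable ones with $\int_0^1u^{m-1}f>0$; see \cite{GK} and \cite[Section 2.2]{DGQ}. For $m=1$ it holds for ignition reactions, bistable ones with $\int_0^1f>0$, and pushed monostable ones \cite{AW,FM,Rothe}. It excludes the pulled semilinear case, which has a logarithmic delay already on the line \cite{Br,Gar,RRR} and is not treated here.

We say that $u$ \emph{spreads} if $u(\cdot,t)\to1$ as $t\to\infty$, uniformly on $\{r\le R\}$ for every $R$. When $\Ric\ge0$, a radially nonincreasing Euclidean solution composed with a distance function is a subsolution, so the Euclidean criteria for spreading in \cite{AW,DGQ} apply. For instance, all compactly supported data then spread if $f(u)=u(1-u)$ and $m>1$.

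In $\R^N$, spreading solutions with compactly supported data advance with speed $c$ \cite{AW,AV}. More precisely, their fronts lie at
\begin{equation}\label{euclid}
|x|=ct-(N-1)\frac\mu c\log t+O(1).
\end{equation}
For $m=1$ this is due to Uchiyama \cite{Uch}, with $\mu=1$; the bounded term depends on the direction in general \cite{Rou,Yag}. For $m>1$ it was proved by Du, Quir\'os and Zhou \cite{DQZ} for the logistic reaction, and by Du, G\'arriz and Quir\'os \cite{DGQ} for general ones. In \cite{DQZ,DGQ}, $-\mu$ is the derivative at $\alpha=0$ of the wave speed for the equation with an added convection term $\alpha(u^m)_x$, and nonradial solutions are trapped between radial ones. For unbounded supports in $\R^N$ and $m=1$, Hamel and Rossi obtained the position up to $o(t)$, and logarithmic estimates for KPP reactions and certain subgraphs; see \cite{HR}.

Much less is known on manifolds. Matano, Punzo and Tesei \cite{MPT} determined the spreading speed for $m=1$ in hyperbolic space. Without symmetry, there are differential Harnack inequalities for Fisher's equation \cite{CLPW}, and results on existence, smoothing and blow-up for porous medium equations, for example \cite{GMeP,GMoP}. We know of no earlier result that locates the front up to $O(1)$ under a curvature inequality alone, even for $m=1$.

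The shape of the answer can be guessed as follows. As in \cite{DQZ}, regard the mean curvature $\alpha$ of the front as a frozen convection coefficient. The front should then move with normal speed $c-\mu\alpha$. The constant is $\mu=1$ if $m=1$, and for $m>1$ it is
\begin{equation}\label{mu}
\mu=\frac{\int_{-\infty}^0\omega}{\int_{-\infty}^0\omega/(m\Phi^{m-1})},\qquad
\omega(z)=\big[(\Phi^m)'(z)\big]^2\exp\int_{-1}^z\frac{c}{m\Phi^{m-1}} .
\end{equation}
On the other hand, if $h=e^{-\lambda\rho}$ solves $\Delta h=\lambda^2h$, then
\begin{equation}\label{rhoeq}
\Delta\rho=\lambda\,(|\nabla\rho|^2-1).
\end{equation}
The hypersurface $\{\rho=ct\}$ therefore moves with speed $c/|\nabla\rho|\approx c-\frac c{2\lambda}\Delta\rho$. The two laws agree to first order if $\lambda=c/(2\mu)$. Accordingly, we let $G$ be the minimal positive Green function of $\lambda^2-\Delta$ and put
\begin{equation}\label{rho}
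\lambda=\frac c{2\mu},\qquad h(x)=\lambda^2\int_{\{r<1\}}G(x,y)\,dy,\qquad \rho=-\frac1\lambda\log h .
\end{equation}

\begin{Theorem}\label{thm}
Assume \eqref{R} and {\rm(W)}, and let the solution $u$ of \eqref{main} spread. For every $\varepsilon\in(0,1)$ there is $C_\varepsilon$ such that, for all $x\in M$ and $t\ge0$,
\begin{align}
u(x,t)&\ge1-\varepsilon&&\text{if }\rho(x)\le ct-C_\varepsilon,\label{low}\\
u(x,t)&\le\varepsilon&&\text{if }\rho(x)\ge ct+C_\varepsilon.\label{up}
\end{align}
If $m>1$, there is $C$ such that
\begin{equation}\label{fb}
u(x,t)=0\quad\text{if }\rho(x)\ge ct+C.
\end{equation}
\end{Theorem}

Estimates \eqref{up} and \eqref{fb} do not require spreading, and their constants depend only on $N,m,f,K_0,\gamma$ and $\varepsilon$. The constant in \eqref{low} depends in addition on the rates in the definition of spreading.

When $S$ is compact, Harnack's inequality gives $h\asymp G(o,\cdot)$ at infinity, so the front lies where $G(o,x)\asymp e^{-\lambda ct}$. In $\R^N$ this is \eqref{euclid}. For $u_t=\Delta u^2+u(1-u)$ one has $c=1$, $\Phi=(1-e^{z/2})_+$, $\mu=1/2$ and $\lambda=1$. On every manifold satisfying \eqref{R}, its free boundary thus lies where the Green function of $1-\Delta$ is comparable to $e^{-t}$.

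The theorem has consequences that do not mention $G$. The first is that fronts have bounded width.

\begin{Corollary}\label{cor1}
Under the hypotheses of Theorem \ref{thm}, for each $\varepsilon\in(0,1)$ there is $R$ such that, for all large $t$, the set $\{u(\cdot,t)>\varepsilon\}$ lies within distance $R$ of $\{u(\cdot,t)\ge1-\varepsilon\}$. If $m>1$, so does $\{u(\cdot,t)>0\}$.
\end{Corollary}

The second relates the delay to the volume of the balls $B_R=B(o,R)$.

\begin{Corollary}\label{cor2}
Suppose in addition that $S$ is compact, and define the lag by $\Lambda(x)=c\inf\{t:u(x,t)\ge\frac12\}-d(o,x)$. For all large $R$,
\[
\frac1{|B_R|}\int_{B_R}\Lambda\ \ge\ \frac\mu c\log\frac{|B_R|}R-C .
\]
If $\Ric\ge0$ and $\inf_RR^{-N}|B_R|>0$, then
\[
\frac1{|B_R|}\int_{B_R}\Big|\Lambda(x)-(N-1)\frac\mu c\log\big(2+d(o,x)\big)\Big|\,dx\le C .
\]
\end{Corollary}

Some restriction on $\gamma$ is necessary: Proposition \ref{counter} shows that Theorem \ref{thm} is false for $\gamma=1$. We do not decide the range $1<\gamma\le3/2$.

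The heuristic argument cannot be followed literally. A Ricci bound gives no pointwise control of $\nabla^2\rho$, and $|\nabla\rho|$ is far from $1$ wherever parts of the front collide. So $\Phi(\rho-ct)$ is not an approximate solution. We compare $u$ instead with a family of large spherical fronts, whose centres range over a band between two level sets of $\rho$. If one of them touches $u$, the optimality of its centre prescribes $|\nabla\rho|$ there. Equation \eqref{rhoeq} then prescribes $\Delta\rho$, and the second variation of length carries this information to the contact point. The radii have to be large at intermediate times and bounded at the initial and final times. The cost of varying them is paid by a quadratic gain in the second variation.

Composing a wave with a distance function is a classical device \cite{ESS}. Two-point arguments under curvature bounds appear, for other purposes, in \cite{AC,AX,Ilm}. The Hopf-Cole transformation behind \eqref{rhoeq} has been used for Euclidean fronts that are graphs in \cite{dRvW,MN,MRR,RR}.

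\medskip
\noindent\textsc{Organization of the paper.} Section 2 constructs the one-dimensional profiles. Section 3 collects the estimates that depend on the curvature. Section 4 contains the comparison argument, which is the core of the proof. In Section 5 we deduce Theorem \ref{thm} and its corollaries and give the counterexample.

\section{Wavefronts and their perturbations}

In this section we compute how the wavefront responds to a small curvature, and we perturb it so as to obtain strict differential inequalities.

If $m>1$ we use the pressure $v=\frac m{m-1}u^{m-1}$ and set $a(v)=(m-1)v$, $\iota=1$, $g(v)=mu^{m-2}f(u)$ and $v_*=\frac m{m-1}$. If $m=1$ we set $v=u$, $a=1$, $\iota=0$, $g=f$ and $v_*=1$. In both cases $g\in C^1([0,v_*])$, $g(0)=0$, $g'(v_*)=f'(1)$, and
\[
\cP v:=v_t-a(v)\Delta v-\iota|\nabla v|^2-g(v)=0\quad\text{where }v>0 .
\]
Let $V$ correspond to $\Phi$ as $v$ does to $u$. On $\{\Phi>0\}$ put
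\[
\beta=\frac{a(V)V''+\iota V'^2}{V'}=-c-\frac{g(V)}{V'} .
\]

\begin{Lemma}\label{corr}
On $\{\Phi>0\}$ the functions $V'$, $V''$, $\beta$, $\beta'$ are bounded, and $v_*-V$, $V'$, $V''$ decay exponentially at $-\infty$. If $m>1$, then $V'(0^-)=-c$. Moreover, there is a $C^1$ function $p$ on $\{\Phi>0\}$, with $p$ and $p'$ bounded, such that
\begin{equation}\label{p}
\mu-cp-a(V)(1+p')-2\beta p=0 .
\end{equation}
\end{Lemma}

\begin{proof}
Since $f'(1)<0$, the state $1$ is a saddle of the wave equation. Hence $-V'/(v_*-V)$ and $V''/V'$ tend at $-\infty$ to the positive root $\nu$ of $m\nu^2+c\nu+f'(1)=0$. As $\beta'=-g'(V)+g(V)V''/V'^2$, the assertions on $V$ and $\beta$ hold near $-\infty$, and $\beta(-\infty)=m\nu$. If $m=1$, they hold near $+\infty$ by (W), and we take $p=0$.

Let $m>1$. The function $(\Phi^m)'+c\Phi$ is Lipschitz and vanishes for $z\ge0$, so $\Phi\,(V'+c)=\int_z^0f(\Phi)=O(|z|\Phi)$. Thus $V'=-c+O(|z|)$ as $z\to0^-$. It follows that $a(V)V''=-V'(V'+c)-g(V)=O(|z|)$. Therefore $V''$ and $\beta'$ are bounded and $\beta=-c+O(|z|)$.

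Write $a$ for $a(V)=m\Phi^{m-1}$. The weight in \eqref{mu} satisfies $\omega'/\omega=(2\beta+c)/a$. This quotient has a positive limit at $-\infty$ and equals $\frac1{(m-1)z}+O(1)$ near $0$. So $\omega$ decays exponentially at $-\infty$, and $\omega=\omega_0|z|^{1/(m-1)}(1+O(|z|))$ near $0$, with $\omega_0>0$. In particular $\mu$ is well defined and positive. Set
\[
p(z)=\frac1{\omega(z)}\int_{-\infty}^z\Big(\frac\mu a-1\Big)\omega=-\frac1{\omega(z)}\int_z^0\Big(\frac\mu a-1\Big)\omega .
\]
Then $ap'=\mu-a-(2\beta+c)p$, which is \eqref{p}. The first formula shows that $p$, and hence $p'$, is bounded near $-\infty$. The second gives $p=-\mu/c+O(|z|)$ near $0$. There $ap'=O(|z|)$, so $p'$ is bounded.
\end{proof}

If $m>1$ we extend $V$ by $-cz$ and $p$ by $-\mu/c$ for $z\ge0$. In all cases we put $\chi(z)=\int_0^zp$. Then $V,\chi\in C^{1,1}(\R)$ and $|\chi(z)|\le C|z|$. To first order in $\alpha$, $V(z+\alpha\chi(z))$ is the wave with convection used in \cite{DQZ}.

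Next we perturb $V$ in the manner of Fife and McLeod \cite{FM} and Rothe \cite{Rothe}. Fix a smooth nonincreasing $\Psi$ with $\Psi=1$ on $(-\infty,-2]$, such that $\Psi=0$ on $[-1,\infty)$ if $m>1$, and $\Psi(z)=e^{-\lambda z}$ on $[1,\infty)$ if $m=1$. Fix a smooth nondecreasing $\Theta$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[-\frac12,\infty)$.

Let $b\in(0,\frac14]$ and let $s=s(t)\ge s_0$ be smooth with $|s'|\le1$. From now on $s_0$ is large, and $o(1)$ denotes quantities that tend to $0$ uniformly as $s_0\to\infty$. The sign $\sigma=1$ refers to lower barriers and $\sigma=-1$ to upper ones. Define
\[
\eta=s^{-1-b},\qquad L=(\log s)^2,\qquad
W(z,t)=v_*-\big(v_*-V(z)\big)\Theta(z/L)-\sigma\eta\Psi(z).
\]

\begin{Lemma}\label{prof}
There is $K=K(m,f)>0$ such that the following holds for large $s_0$.

{\rm(i)} $W=v_*-\sigma\eta$ for $z\le-L$, and $\cP(v_*-\eta)<0$. The set $\{W(\cdot,t)\ge0\}$ is an interval unbounded below, and $W_z\le0$ in a neighbourhood of it. Unless $m=1$ and $\sigma=-1$, we have $W<0$ for $z>L$.

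{\rm(ii)} Let $\psi=W(\zeta(x,t),t)$. Suppose that at some point $0\le\psi\le v_*$ and, for some number $\ell$,
\begin{gather}
\sigma\Delta\zeta\le\sigma\ell,\qquad |\zeta_t+c|+\big||\nabla\zeta|^2-1\big|+|\ell|\le s^{-1/3},\notag\\
\sigma\big[\zeta_t+c-a(V(\zeta))\,\ell-\beta(\zeta)(|\nabla\zeta|^2-1)\big]\ge K\eta/2 .\label{phase}
\end{gather}
Then $\sigma\cP\psi<0$ at that point. If $m>1$ and $\psi=0$, then $\cP\psi$ means $\psi_t-|\nabla\psi|^2$, and no condition on $\Delta\zeta$ is needed.

{\rm(iii)} Let $m=1$ and $\sigma=-1$. Then $\cP\psi>0$ at every point where $\zeta>2L$, $|\nabla\zeta|\le1$ and $\zeta_t-\Delta\zeta\le-c+s_0^{-1/3}$.
\end{Lemma}

\begin{proof}
(i) We have $\cP(v_*-\eta)=-\eta'-g(v_*-\eta)=(f'(1)+o(1))\eta<0$. The function $v_*-(v_*-V)\Theta(z/L)$ is nonincreasing, and $\eta|\Psi'|<|V'|$ on any fixed compact set. This settles the remaining claims unless $m=\sigma=1$. In that case $\lambda=c/2$, and by (W) the function $e^{\lambda z}\Phi$ eventually has negative derivative and decays exponentially. Since $e^{\lambda z}W=e^{\lambda z}\Phi-\eta$ for $z\ge1$, the claims follow.

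(ii) For a function $Z$ of one variable, evaluated at $\zeta$, put
\[
Q[Z]=Z'\zeta_t-a(Z)\big(Z'\ell+Z''|\nabla\zeta|^2\big)-\iota Z'^2|\nabla\zeta|^2-g(Z).
\]
Since $a(W)W_z\le0$, we have $\sigma\cP\psi\le\sigma(W_t+Q[W])$. By the definition of $\beta$, $Q[V]$ is $V'$ times the bracket in \eqref{phase}.

The cut-off $\Theta$ acts only where $z\le-L/2$. There $\Psi=1$, and the cut-off changes $V$ and its derivatives by less than any power of $1/s$. Let $\hat\Psi=\Psi$ if $m=1$ and $\hat\Psi=1$ if $m>1$. Expanding in $\eta$, we get $W_t+Q[W]=Q[V]-\sigma\eta\,(\mathcal L\Psi+o(1)\hat\Psi)$, where
\[
\mathcal L\Psi=-c\Psi'-a(V)\Psi''-(m-1)V''\Psi-2\iota V'\Psi'-g'(V)\Psi .
\]
Therefore
\[
\sigma\cP\psi\le-\eta\big(\tfrac K2|V'|+\mathcal L\Psi-o(1)\hat\Psi\big).
\]
At $-\infty$, $\mathcal L\Psi\to-f'(1)>0$. If $m=1$, then $\mathcal L\Psi/\Psi\to c^2/4-f'(0)>0$ at $+\infty$. If $m>1$, only $\zeta\le0$ is relevant. On the remaining compact interval $|V'|$ is bounded below. A large $K$ thus makes $\frac K2|V'|+\mathcal L\Psi$ exceed a positive multiple of $\hat\Psi$.

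(iii) For $z>2L$, (W) gives $|\Phi|+|\Phi'|+|\Phi''|=o(1)\eta e^{-\lambda z}$. Hence
\[
\cP\psi\ge\eta e^{-\lambda\zeta}\big(\lambda c-\lambda^2-f'(0)-o(1)\big)>0.\qedhere
\]
\end{proof}

To use these inequalities at the free boundary, we need the fact that $v$ is a viscosity solution. This is known in $\R^N$ \cite{CV}, and we include the short local argument. Let $\Sigma$ be the closure of $\{v>0\}$ in $M\times[0,\infty)$. For $m=1$ this is the whole of $M\times[0,\infty)$.

\begin{Lemma}\label{touch}
Let $\psi=v$ at $(x_0,t_0)$, with $t_0>0$. Assume that $\psi$ is $C^2$ near this point, or only $C^{1,1}$ if $m>1$ and $v(x_0,t_0)=0$.

{\rm(a)} If $\psi\le v$ nearby for $t\le t_0$, then $\cP\psi(x_0,t_0)\ge0$.

{\rm(b)} If $(x_0,t_0)\in\Sigma$ and $\psi\ge v$ at nearby points of $\Sigma$ with $t\le t_0$, then $\cP\psi(x_0,t_0)\le0$.

Moreover, every point of $\Sigma$ with $t>0$ is a limit of earlier points of $\Sigma$.
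\end{Lemma}

\begin{proof}
Only the case $m>1$, $v(x_0,t_0)=0$ needs an argument. Suppose that (b) fails. Replace $\psi$ by its first order Taylor polynomial in local coordinates plus a large multiple of $|x-x_0|^2+(t-t_0)^2$. Now $\psi$ is smooth and the contact is strict.

For small $\epsilon>0$, $(\psi-\epsilon)_+$ is the pressure of a weak supersolution in a fixed small cylinder around $(x_0,t_0)$. Indeed, $\cP(\psi-\epsilon)>0$ where $\psi>\epsilon$, and the flux vanishes where $\psi=\epsilon$. By compactness, $(\psi-\epsilon)_+\ge v$ on the parabolic boundary, provided $\epsilon$ is small and the cylinder ends shortly after $t_0$. By comparison $v$ vanishes near $(x_0,t_0)$, contradicting $(x_0,t_0)\in\Sigma$.

If (a) fails, we subtract the quadratic term and use the subsolution $(\psi+\epsilon)_+$. This gives $v(x_0,t_0)\ge\epsilon$, again a contradiction. Finally, at a point violating the last assertion, $\psi=t-t_0$ would violate (b).
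\end{proof}

\section{Estimates from the curvature bound}

Here we gather the geometric facts needed later. In this section and the next, $S$ may be any closed set containing $o$, with $r$, $h$, $\rho$ defined from it. The letter $C$ denotes constants depending only on $N,m,f,K_0,\gamma$.

We use Laplacian comparison: on a ball $B(x,R)$ where $\Ric\ge-\kappa$, the function $d=d(x,\cdot)$ satisfies $\Delta d\le(N-1)/d+\sqrt{(N-1)\kappa}$ weakly. In particular, $\varphi_x=\sqrt{1+d^2}$ satisfies $|\nabla\varphi_x|\le1$ and $\Delta\varphi_x\le C$ on $M$.

\begin{Lemma}\label{green}
The function $\rho$ is continuous and nonnegative. In $\{r>1\}$ it is smooth, solves \eqref{rhoeq} and has no local minimum. Moreover,
\begin{gather}
|\nabla\rho|\le1+Cr^{-\gamma/2}\quad\text{in }\{r\ge3\},\label{grad}\\
\min_{\bar B(x,R)}\rho\le\rho(x)-(R-1)/C\quad\text{if }1\le R\le r(x)-1,\label{desc}\\
r/C-C\le\rho\le r+C(1+r)^{1/4}.\label{size}
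\end{gather}
\end{Lemma}

\begin{proof}
We have $0<h\le1$ and $(\lambda^2-\Delta)h=\lambda^2\mathbf 1_{\{r<1\}}$, which gives the first assertions.

The Li-Yau estimate \cite[Theorem 1.2]{LY} states the following. If $\Ric\ge-\kappa$ on $B(x,2R)$, $U$ is a positive solution of the heat equation there for $t>0$, and $1<\theta\le2$, then at $x$
\[
\frac{|\nabla U|^2}{U^2}-\theta\frac{U_t}U\le C_N\Big(\frac1{(\theta-1)R^2}+\frac{\sqrt\kappa}R+\frac\kappa{\theta-1}+\frac1t\Big).
\]
Take $U=e^{\lambda^2t}h$, $R=r(x)/4$, $\kappa=Cr(x)^{-\gamma}$ and $\theta=1+r(x)^{-\gamma/2}$, and let $t\to\infty$. Since $\gamma\le2$, this gives \eqref{grad}.

For small $\epsilon>0$ we have $\Delta e^{\epsilon\varphi_x}\le\lambda^2e^{\epsilon\varphi_x}$. The maximum principle in $B(x,R)$ yields $h(x)\le e^{-\epsilon(R-1)}\max_{\bar B(x,R)}h$. This is \eqref{desc}, and it implies the lower bound in \eqref{size}.

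For $x\in S$ and a large constant $n$, the function $\phi=e^{-nd(x,\cdot)^2}-e^{-16n}$ satisfies $(\lambda^2-\Delta)\phi\le C\mathbf 1_{B(x,1)}$ in $B(x,4)$. Hence $h\ge\phi/C$ there, and so $\rho\le C$ on $\{r\le3\}$. Integrating \eqref{grad} along a shortest path to $S$ gives the upper bound in \eqref{size}.
\end{proof}

\begin{Lemma}\label{crude}
Let $\operatorname{supp}u_0\subset S$. If $m=1$, then $u(x,t)\le Ce^{Ct-3\lambda r(x)}$. If $m>1$, then $u(x,t)=0$ for $r(x)\ge2+Ct$.
\end{Lemma}

\begin{proof}
Fix $x$. For large $C$, the functions
\[
\min\big\{1,e^{Ct+3\lambda(\varphi_x-r(x))}\big\}\quad(m=1),\qquad
v_*\min\big\{1,(\varphi_x-r(x)+1+Ct)_+\big\}\quad(m>1)
\]
correspond to weak supersolutions, and they equal $v_*$ on $S$. They therefore dominate $v$. Evaluate them at $x$.
\end{proof}

The next lemma lets a point $y$ follow a point $x$ at an adjustable rate $\vartheta$. For $\vartheta=0$ it provides Calabi's smooth upper support for the distance \cite{Cal}.

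\begin{Lemma}\label{two}
Let $\Gamma:[0,d_0]\to M$ be a unit speed minimizing geodesic from $y_0$ to $x_0\ne y_0$, along which $\Ric\ge-\kappa$, with $\kappa\ge0$. Identify tangent spaces along $\Gamma$ by parallel transport. For $\vartheta\in[0,2]$ put $\mathcal Y(\exp_{x_0}X)=\exp_{y_0}(\vartheta X)$. Near $x_0$ there is a smooth function $\tilde d(x)\ge d(x,\mathcal Y(x))$ such that, at $x_0$,
\[
\tilde d=d_0,\qquad\nabla\tilde d=(1-\vartheta)\Gamma',\qquad
\Delta\tilde d\le\frac{(N-1)(1-\vartheta)^2}{d_0}+4\kappa d_0 .
\]
For smooth $\phi$ we also have $\nabla(\phi\circ\mathcal Y)=\vartheta\nabla\phi(y_0)$ and $\Delta(\phi\circ\mathcal Y)=\vartheta^2\Delta\phi(y_0)$ at $x_0$.
\end{Lemma}

\begin{proof}
Let $j$ be affine with $j(0)=\vartheta$ and $j(d_0)=1$. Let $\tilde d(\exp_{x_0}X)$ be the length of the curve $l\mapsto\exp_{\Gamma(l)}(j(l)X)$. The first variation formula gives the gradient. The transversal curves are geodesics, so the second variation has no boundary terms. Summing it over an orthonormal basis containing $\Gamma'$ gives
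\[
\Delta\tilde d(x_0)=\int_0^{d_0}\big[(N-1)j'^2-j^2\Ric(\Gamma',\Gamma')\big]\,dl .
\]
The last assertion is immediate in normal coordinates.
\end{proof}

\section{Comparison with a family of spherical fronts}

Throughout this section $S$ is compact, so $\rho$ is proper by \eqref{size}. We work on a time interval $[0,T]$ with $T\ge s_0$. Constants do not depend on $S$, $T$ or $s_0$, except those written $C_T$.

Take $b=(\gamma-\frac32)/4\in(0,\frac18]$ and
\[
s=s_0+\frac{t(T-t)}T,\qquad A=s^{1/2+2b},\qquad\delta=s^{-1-2b},
\]
with $\eta$, $L$, $W$, $K$ as in Section 2. Then $|s'|\le1$, $|s''|\le3/s$, and
\begin{equation}\label{scales}
As^{-2}\le As^{-\gamma}=\delta,\qquad LA^{-2}\le\delta,\qquad As^{-\gamma/2}=s^{-1/4},\qquad\delta=o(1)\eta .
\end{equation}
Since $s\ge s_0+\frac12\min\{t,T-t\}$, we also have $K\int_0^T\eta\le Cs_0^{-b}\le1$.

\subsection{The barriers}
Put
\[
\xi(y,t)=\rho(y)-ct-s_0,\qquad\tau(y,t)=\frac{\xi}A+2\sigma .
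\]
We call $(y,t)$ \emph{admissible} if $-1\le\tau\le1$ when $\sigma=1$, and if $\tau\ge-1$ when $\sigma=-1$. Thus the centres $y$ lie behind $\{\xi=0\}$ for the lower barrier and ahead of it for the upper one.

An admissible pair has $\rho(y)\ge ct+s_0-3A\ge s/C$. By Lemma \ref{green}, \eqref{R} and the fact that $o\in S$,
\begin{equation}\label{local}
r\ge s/C,\qquad\Ric\ge-Cs^{-\gamma},\qquad|\nabla\rho|\le1+Cs^{-\gamma/2}\qquad\text{in }B(y,10A).
\end{equation}
Also, $\tau_t<0$ where $|\tau|\le1$. Hence an admissible pair stays admissible when $t$ is slightly decreased, unless $\sigma=\tau=1$. In that case it is a limit of admissible pairs $(y',t)$ with $\tau<1$, because $\rho$ has no local minimum.

Let $J(\tau)=\sqrt{1+\tau^2}$, and let $B\ge2N/\lambda$ be a constant that will be fixed in Lemma \ref{move}. Define
\begin{gather*}
Y(y,t)=\xi+\sigma BJ(\tau)+\sigma K\int_0^t\eta,\qquad k=\frac{\sigma BJ'(\tau)}A,\\
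\alpha(y,t)=-\frac k\mu\Big(c+\frac{\xi A'}A\Big)\Theta(-\tau/4).
\end{gather*}
At admissible pairs we have $|\alpha|\le C/A$ and
\begin{equation}\label{Y}
\nabla Y=(1+k)\nabla\rho,\qquad Y_t=-c-k\Big(c+\frac{\xi A'}A\Big)+\sigma K\eta .
\end{equation}
Where $|\tau|\le1$, using $c/\mu=2\lambda$ and $|\nabla\rho|+|\Delta\rho|\le C$, we obtain
\begin{equation}\label{alpha}
\begin{gathered}
Y_t=-c+\mu\alpha+\sigma K\eta,\qquad\alpha=-2\lambda k\,\big(1+O(A/s)\big),\\
|\alpha_t|+|\nabla\alpha|+|\Delta\alpha|\le CA^{-2}.
\end{gathered}
\end{equation}

We also smooth the distance near the diagonal. Fix a smooth function $D_1$ on $[0,\infty)$, constant near $0$, with $0\le D_1'\le1$ and $D_1(d)=d$ for $d\ge1$. Let $D(d)=\sqrt{s_0}\,D_1(d/\sqrt{s_0})$. Then $D(d)\ge d$, with equality for $d\ge\sqrt{s_0}$ and in particular for $d\ge A/4$. Moreover $D''+ND'/d\le Cs_0^{-1/2}$.

The spherical front with centre $y$ is the function $w$ defined by
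\[
z(x,y,t)=Y(y,t)+\sigma D(d(x,y)),\qquad\zeta=z+\alpha(y,t)\chi(z),\qquad w=W(\zeta,t).
\]
For fixed $\alpha$, $\zeta$ is an increasing function of $z$, and $|\zeta-z|\le C|z|/A$. Let $\cK$ be the closed set of triples $(x,y,t)$ such that $(y,t)$ is admissible and, if $\sigma=-1$, $(x,t)\in\Sigma$.

\begin{Theorem}\label{comp}
Let $s_0$ be large, depending only on $N,m,f,K_0,\gamma$.

{\rm(a)} Let $\sigma=1$ and let $u$ be any solution, whatever its initial support. If $v(x,0)>w(x,y,0)$ for all $(x,y,0)\in\cK$, then $v(x,t)>w(x,y,t)$ on $\cK$.

{\rm(b)} Let $\sigma=-1$. If $\operatorname{supp}u_0\subset S$, then $v(x,t)<w(x,y,t)$ on $\cK$.
\end{Theorem}

The proof requires two lemmas. The first shows that a centre placed too far forward can be improved.

\begin{Lemma}\label{move}
The constant $B=B(N,\lambda)$ can be chosen so that the following holds. Let $(y,t)$ be admissible with $\tau\ge1$, and let $d_0=d(x,y)$. Suppose that either $\sigma=-1$ and $d_0\ge A$, or $\sigma=1$ and $A/2\le d_0\le2A$. Then there is an admissible pair $(y_1,t)$ with
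\[
\sigma z(x,y_1,t)\le\sigma z(x,y,t)-1 .
\]
\end{Lemma}

\begin{proof}
Let $\sigma=-1$. Take $y_1$ at distance $A/2$ from $y$ on a minimizing geodesic to $x$. By \eqref{local} and \eqref{scales}, $\xi(y_1,t)\ge\xi(y,t)-A/2-o(1)$, so $(y_1,t)$ is admissible. As a function of $\xi$, $Y$ is increasing with slope at most $2$. Since $J$ is convex,
\[
z(x,y_1,t)-z(x,y,t)\ge B\big[J(\tau)-J(\tau-\tfrac12)\big]-o(1)\ge B\big[J(1)-J(\tfrac12)\big]-o(1).
\]
This is at least $1$ if $B\ge8$.

Let $\sigma=1$, and write $d=d(x,\cdot)$. By \eqref{local} and \eqref{scales}, $\Delta d\le N/d$ in $B(x,5A)$. Let $I$ be the regular solution of $I''+\frac NdI'=\lambda^2I$ with $I(0)=1$. It is increasing, and $I(d)\asymp(1+d)^{-N/2}e^{\lambda d}$. Hence $\Delta I(d)\le\lambda^2I(d)$ weakly in
\[
\Omega=\{\xi(\cdot,t)>-2A\}\cap B(x,5A).
\]
This set contains $y$, and $\Delta h=\lambda^2h$ in it. By the maximum principle there is $y_1\in\partial\Omega$ with $h(y)/I(d_0)\le h(y_1)/I(d_1)$, where $d_1=d(x,y_1)$.

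Since $\xi(y,t)=-A$, we have $h(y_1)\le e^{\lambda A}h(y)$, and so $I(d_1)\le e^{\lambda A}I(d_0)$. As $d_1\le10d_0$, this gives $d_1\le d_0+A+C_0$ with $C_0=C_0(N,\lambda)$. In particular $d_1<5A$, so $\xi(y_1,t)=-2A$. Therefore
\[
z(x,y_1,t)-z(x,y,t)\le-A-B(\sqrt2-1)+A+C_0,
\]
which is at most $-1$ for large $B$.
\end{proof}

\begin{Lemma}\label{compact}
In both cases of Theorem \ref{comp}, the contact set
\[
\mathcal C=\{(x,y,t)\in\cK:\ \sigma(v-w)\le0\}
\]
is compact and contains no point with $t=0$. For fixed $(x,t)$, the functions $\sigma z$ and $\sigma\zeta$ attain their minima over the admissible $y$, if there are any.
\end{Lemma}

\begin{proof}
Let $\sigma=1$. The admissible pairs form a compact set. By Lemma \ref{prof}(i),
\begin{equation}\label{reach}
w\ge0\quad\Longrightarrow\quad z\le2L\quad\Longrightarrow\quad d(x,y)\le4A .
\end{equation}
All the claims follow from this and the hypothesis at $t=0$.

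Let $\sigma=-1$. Since $J(\tau)\ge\tau$, we have $Y\le(1-B/A)\rho(y)+2B$. Using \eqref{size} and $d(x,y)\ge r(y)-r(x)$, we get
\[
z\le r(x)-r(y)/C_T+C_T .
\]
So $z$ and $\zeta$ tend to $-\infty$ as $y\to\infty$, and the extrema are attained.

On $\mathcal C$ the point $x$ stays bounded by Lemma \ref{crude}; for $m=1$ we use that $w\ge\eta\Psi(z)\ge e^{-\lambda r(x)}/C_T$. Also $w\le v\le v_*$ on $\mathcal C$, which forces $z\ge-2L$. Hence $y$ stays bounded as well.

Suppose that $(x,y,0)\in\mathcal C$. Then $r(x)\le2$, by Lemma \ref{crude} if $m>1$, and because $w>0$ if $m=1$. Let $y'$ maximize $z(x,\cdot,0)$. By \eqref{local}, $d(x,y')\ge s_0/C>A$, so $\tau(y',0)<1$ by Lemma \ref{move}. Then $z(x,y,0)\le z(x,y',0)\le3A-s_0/C<-2L$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{comp}}
Suppose that $\mathcal C\ne\emptyset$, and take $(x_0,y_0,t_0)\in\mathcal C$ with $t_0>0$ minimal. Every point of $\cK$ at time $t_0$ is a limit of earlier points of $\cK$, by Lemma \ref{touch} and the remarks after \eqref{local}. Hence
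\begin{equation}\label{first}
\sigma(v-w)\ge0\quad\text{on }\cK\cap\{t\le t_0\},\qquad v=w\quad\text{at }(x_0,y_0,t_0).
\end{equation}
By the monotonicity of $W$, we may assume that $y_0$ minimizes $\sigma\zeta(x_0,\cdot,t_0)$ among admissible centres. Write $z_0$, $\tau_0$ for the values at the contact point and $d_0=d(x_0,y_0)$. If $d_0>0$, let $\Gamma$ be a minimizing geodesic from $y_0$ to $x_0$.

\smallskip
\noindent\textsc{Step 1.} \emph{The case $z_0<-2L$ is impossible.}

In this case $w=v_*-\sigma\eta$ near the contact point. Since $v\le v_*$, we must have $\sigma=1$. Moving $y_0$ slightly, we may assume that $\tau_0<1$. By \eqref{first}, $v_*-\eta(t)$ then touches $v$ from below at $(x_0,t_0)$. This contradicts Lemmas \ref{prof}(i) and \ref{touch}(a).

\smallskip
\noindent\textsc{Step 2.} \emph{The case $z_0>2L$ is impossible.}

Since $w=v\ge0$, here $m=1$ and $\sigma=-1$, so $\zeta=z$. If $\tau_0<1$, then $d_0\le Y\le3A$. If $\tau_0\ge1$, then $d_0<A$ by Lemma \ref{move}. In both cases $d_0\le3A$.

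We claim that $Y_t\le-c+C/A$ at $(y_0,t_0)$. By \eqref{Y}, it suffices to show that $BJ'(\tau_0)\xi A'/A^2\le C/A$. This is clear if $\tau_0<1$. It is also clear if $\tau_0\ge1$ and $t_0\ge T/2$, since then $A'\le0$. If $t_0<T/2$, then $t_0\le2s$. By \eqref{size} and Lemma \ref{crude},
\[
z_0\le\xi\le\rho(y_0)\le2r(x_0)+6A+C,\qquad
\eta e^{-\lambda z_0}\le u(x_0,t_0)\le Ce^{Cs-3\lambda r(x_0)} .
\]
These give $r(x_0)\le Cs$, hence $\xi\le Cs$, and the claim follows.

Let $\tilde z(x,t)=Y(y_0,t)-D(\tilde d(x))$, with $\tilde d$ from Lemma \ref{two} for $\vartheta=0$. If $d_0=0$, use the constant $D(0)$ in place of $D(\tilde d)$. For $d_0>0$ we have $\Delta\tilde d\le N/d_0$ at $x_0$, by \eqref{local} and \eqref{scales}. Hence, at $(x_0,t_0)$,
\[
|\nabla\tilde z|\le1,\qquad\tilde z_t-\Delta\tilde z\le-c+Cs_0^{-1/2}.
\]
The function $W(\tilde z,t)$ touches $v$ from above, which contradicts Lemmas \ref{prof}(iii) and \ref{touch}(b).

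\smallskip
\noindent\textsc{Step 3.} \emph{We have $-1\le\tau_0<1$ and $A/2\le d_0\le4A$.}

We now know that $|z_0|\le2L$, so $d_0=(2-\sigma\tau_0)A+O(L+|\tau_0|)$. If $\tau_0\ge1$, Lemma \ref{move} gives an admissible $y_1$ with $\sigma z(x_0,y_1,t_0)\le\sigma z_0-1$. Since $\zeta$ increases with $z$,
\[
\sigma\zeta(x_0,y_1,t_0)\le\sigma z_0-1+CL/A<\sigma z_0-CL/A\le\sigma\zeta(x_0,y_0,t_0).
\]
This contradicts the choice of $y_0$. So $\tau_0<1$, and the bounds on $d_0$ follow.

\smallskip
\noindent\textsc{Step 4.} \emph{For a suitable $\vartheta\in[0,2]$ in Lemma \ref{two}, the function $\tilde z(x,t)=Y(\mathcal Y(x),t)+\sigma\tilde d(x)$ satisfies at $(x_0,t_0)$}
\begin{equation}\label{key}
\tilde z_t=-c+\mu\alpha+\sigma K\eta,\qquad|\nabla\tilde z|^2=1+O(\delta),\qquad\sigma\Delta\tilde z\le\sigma\alpha+C\delta .
\end{equation}

The first relation is in \eqref{alpha}. By Lemma \ref{two}, \eqref{local}, \eqref{scales} and Step 3,
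\begin{equation}\label{coupled}
\nabla\tilde z=\vartheta\nabla Y+\sigma(1-\vartheta)\Gamma',\qquad
\sigma\Delta\tilde z\le\vartheta^2\sigma\Delta Y+\frac{2N(1-\vartheta)^2}A+C\delta .
\end{equation}

If $\tau_0=-1$, take $\vartheta=0$. Here $k=-\sigma B/(\sqrt2A)$, so $\sigma\alpha\ge\lambda B/A\ge2N/A$ by \eqref{alpha}. This gives \eqref{key}.

If $-1<\tau_0<1$, all $y$ near $y_0$ are admissible. In $\sigma\zeta(x_0,y,t_0)$, replace $d(x_0,y)$ by the smooth upper support at $y_0$ given by Lemma \ref{two}, with $\vartheta=0$ and the two points exchanged. Its gradient is $-\Gamma'$, and the resulting function still has a minimum at $y_0$. Thus
\[
(1+\alpha p(z_0))(\nabla Y-\sigma\Gamma')+\chi(z_0)\nabla\alpha=0 .
\]
Since $|\chi(z_0)\nabla\alpha|\le CLA^{-2}\le C\delta$, we get $\nabla Y=\sigma\Gamma'+O(\delta)$. This proves the second relation in \eqref{key} for every $\vartheta$.

It also gives $|\nabla\rho|^2=(1+k)^{-2}+O(\delta)$ at $y_0$. Therefore, by \eqref{rhoeq},
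\[
\Delta Y=(1+k)\lambda\,(|\nabla\rho|^2-1)+O(A^{-2})=-2\lambda k+O(\delta).
\]
Put $H=-2\sigma\lambda k$, so that $A|H|\le2\lambda B$. Choose
\[
\vartheta=1-\theta AH\in[0,2],\qquad\theta=(2\lambda B+2N)^{-1}.
\]
Then \eqref{coupled} yields
\[
\sigma\Delta\tilde z\le H-\theta AH^2\,(2-\theta AH-2N\theta)+C\delta\le H-\theta AH^2+C\delta .
\]
On the other hand, by \eqref{alpha} and Young's inequality,
\[
\sigma\alpha\ge H-C|H|A/s\ge H-\theta AH^2-CAs^{-2}.
\]
As $As^{-2}\le\delta$, the third relation in \eqref{key} follows.

\smallskip
\noindent\textsc{Step 5.} \emph{Conclusion.}

Let $\tilde\zeta(x,t)=\tilde z+\alpha(\mathcal Y(x),t)\chi(\tilde z)$ and $\psi=W(\tilde\zeta,t)$. In both cases of Step 4, the pair $(\mathcal Y(x),t)$ is admissible for $(x,t)$ near $(x_0,t_0)$ with $t\le t_0$. Moreover $\sigma\tilde\zeta\ge\sigma\zeta(x,\mathcal Y(x),t)$, with equality at $(x_0,t_0)$. By \eqref{first} and the monotonicity of $W$, the function $\psi$ touches $v$ as in Lemma \ref{touch}(a) if $\sigma=1$, and as in Lemma \ref{touch}(b) if $\sigma=-1$. Hence $\sigma\cP\psi\ge0$ at $(x_0,t_0)$.

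We now differentiate $\tilde\zeta$. The terms containing derivatives of $\alpha$ are $O(LA^{-2})$. So \eqref{key} gives, with $p$ and $p'$ evaluated at $z_0$,
\begin{gather*}
\tilde\zeta_t=-c+\alpha(\mu-cp)+\sigma K\eta+O(\delta),\qquad|\nabla\tilde\zeta|^2=1+2\alpha p+O(\delta),\\
\sigma\Delta\tilde\zeta\le\sigma\ell,\qquad\text{where }\ell=\alpha(1+p')+\sigma C\delta .
\end{gather*}
If $m>1$, then $z_0\le0$ because $w\ge0$. If moreover $z_0=0$, then $a(V)=0$; we omit the last line and take $\ell=0$.

The functions $a(V)$ and $\beta$ are Lipschitz, and $|\tilde\zeta-z_0|\le CL/A$ at the contact point. Evaluating them at $z_0$ therefore changes the left side of \eqref{phase} by $O(\delta)$. That left side thus equals
\[
K\eta+\sigma\alpha\big[\mu-cp-a(V)(1+p')-2\beta p\big]+O(\delta).
\]
The bracket vanishes by \eqref{p}, and $\delta=o(1)\eta$, so \eqref{phase} holds. The smallness condition of Lemma \ref{prof}(ii) holds because $C/A\le s^{-1/3}$. That lemma gives $\sigma\cP\psi<0$, a contradiction. \qed

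\section{Location of the front and some remarks}

We now evaluate the barriers at the final time, where all their parameters are bounded. Write $A_0$ and $\eta_0$ for the values of $A$ and $\eta$ at $s=s_0$, that is, at $t=0$ and $t=T$.

\subsection{Proof of Theorem \ref{thm}}
Let $S=\operatorname{supp}u_0$ and $S_n=S\cap\bar B(o,n)$. Let $\rho_n$ be the function associated with $S_n$. By monotone convergence, $\rho_n$ decreases to $\rho$.

\smallskip
\noindent\emph{Upper bounds.} Let $u_n\nearrow u$ be solutions with initial supports in $S_n$, and let $v_n$ correspond to $u_n$. Suppose that $T\ge s_0$ and $\rho(x)\ge cT+s_0+A_0$. Apply Theorem \ref{comp}(b) to $S_n$ and $u_n$. The pair $(x,T)$ is admissible, with $\xi\ge A_0$, and
\[
z(x,x,T)\ge\xi-B(1+\xi/A_0)-1-\sqrt{s_0}\ge A_0/2 .
\]
If $m>1$, then $w(x,x,T)<0$, so $v_n<w$ cannot hold there. Hence $(x,T)\notin\Sigma$ and $u_n(x,T)=0$. If $m=1$, then $u_n(x,T)\le\Phi(A_0/2)+\eta_0\le\varepsilon$ for large $s_0$.

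Letting $n\to\infty$ proves \eqref{up} and \eqref{fb} for $t\ge s_0$. For $t<s_0$ they follow from Lemma \ref{crude} and \eqref{size}.

\smallskip
\noindent\emph{Lower bound.} Fix $s_0$ so large that $v\ge v_*-\eta_0$ implies $u\ge1-\varepsilon$. By \eqref{size}, there is $R$ such that $\{r\le R\}$ contains the closed $4A_0$-neighbourhood of $\{\rho\le(c+1)s_0\}$. Since $u$ spreads, there is $t_1$ such that
\[
v>v_*-\eta_0\quad\text{on }\{r\le R\}\times[t_1,\infty).
\]
This proves \eqref{low}, with $C_\varepsilon=ct_1$, at points where $\rho(x)\le(c+1)s_0$.

For any other $x$, put $T=(\rho_n(x)-s_0+2A_0)/c$, so that $s_0\le T\le\rho_n(x)/c$. Consider the lower barrier for $S_n$ on $[0,T]$. At time $0$ we have $w\le v_*-\eta_0$, and admissible centres satisfy $\rho\le\rho_n\le s_0$. By \eqref{reach}, $w<0$ at time $0$ outside $\{r\le R\}$. Hence Theorem \ref{comp}(a) applies to $u(\cdot,t'+\cdot)$ for every $t'\ge t_1$.

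The pair $(x,T)$ has $\tau=0$, and $z(x,x,T)\le-2A_0+B+1+\sqrt{s_0}\le-A_0$. Thus $v(x,t'+T)>v_*-\eta_0$. This shows that $u(x,t)\ge1-\varepsilon$ for all $t\ge\rho_n(x)/c+t_1$. Letting $n\to\infty$ gives \eqref{low}. \qed

\subsection{Proof of the corollaries}
For Corollary \ref{cor1}, suppose that $u(x,t)>\varepsilon$, or that $m>1$ and $u(x,t)>0$. Then $\rho(x)\le ct+C'$, with $C'$ independent of $x$ and $t$. Let $R$ be large. If $r(x)\ge R+1$, then \eqref{desc} gives a point of $\bar B(x,R)$ where $\rho\le ct-C_\varepsilon$, and \eqref{low} applies there. If $r(x)<R+1$, then $u(x,t)\ge1-\varepsilon$ for large $t$ by spreading.

For Corollary \ref{cor2}, write $d=d(o,\cdot)$ and allow constants to depend on $M$ and $u$. By Theorem \ref{thm}, $\Lambda=\rho-d+O(1)$. Since $S$ is compact, $h\in H^1(M)$. Following Agmon \cite{Ag}, we test its equation with $he^{2\phi}$, where $\phi=(\lambda-1/R)\min\{d,n\}$ and $R\ge1/\lambda$. This gives
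\[
\int_M|\nabla(he^\phi)|^2+(\lambda^2-|\nabla\phi|^2)h^2e^{2\phi}=\lambda^2\int_{\{r<1\}}he^{2\phi}\le C .
\]
Here $\lambda^2-|\nabla\phi|^2\ge\lambda/R$. Taking $n\ge R$, we find $\int_{B_R}e^{-2\lambda(\rho-d)}\le CR$. Since $1/(2\lambda)=\mu/c$, Jensen's inequality gives the first assertion.

If $\Ric\ge0$, the radial Green function of $\lambda^2-\Delta$ in $\R^N$, composed with $d$, is a subsolution in $\{d>1\}$. By the maximum principle, $h\ge C^{-1}(2+d)^{-(N-1)/2}e^{-\lambda d}$. Hence $\Lambda-(N-1)\frac\mu c\log(2+d)$ is bounded above. Under Euclidean volume growth, the first assertion shows that its mean over $B_R$ is bounded below. The mean of its absolute value is therefore bounded. \qed

\subsection{Remarks on the curvature condition}
Consider a rotationally symmetric manifold whose spheres of radius $d$ have area $\mathcal S(d)$, and put $H=\mathcal S'/\mathcal S$. If $S$ is a ball centred at the pole, then $\phi=\sqrt{\mathcal S}\,h$ solves
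\begin{equation}\label{ode}
\phi''=\big(\lambda^2+\tfrac14H^2+\tfrac12H'\big)\phi\quad\text{for large }d .
\end{equation}
If $H^2+|H'|$ is integrable at infinity, this gives $\rho=d+\frac\mu c\log\mathcal S(d)+O(1)$. The choice $\mathcal S=\exp(d^\theta)$ for large $d$, with $0<\theta<1/4$, satisfies \eqref{R}. So Theorem \ref{thm} also covers algebraic delays, here $\frac\mu c(ct)^\theta+O(1)$. For $\theta=1/2$, the terms of second order in the curvature are no longer integrable, and the formula breaks down.

\begin{Proposition}\label{counter}
Let $m=1$ and assume {\rm(W)}. There are a manifold with $\Ric\ge-K_0(1+d(o,x))^{-1}$ and a spreading solution with compactly supported datum such that
\[
\rho(x)=ct-\frac{\log t}{2c^2}+O(1)\quad\text{on }\{u(\cdot,t)=\tfrac12\}\quad\text{as }t\to\infty .
\]
\end{Proposition}

\begin{proof}
Take $\mathcal S(d)=e^{2\sqrt d}$ for $d\ge1$. Then $\Delta d=H=d^{-1/2}$ there, and the Ricci bound holds. Let $X'=c-X^{-1/2}$ with $X(0)=s_0$. We use Lemma \ref{prof} with $s=s_0+t$, $b=1/4$ and
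\[
\zeta=d-X(t)+\sigma K\int_0^t\eta .
\]
Where $|\zeta|\le2L$, we have $|\nabla\zeta|=1$ and
\[
\zeta_t+c-\Delta\zeta=\sigma K\eta+X^{-1/2}-d^{-1/2}=\sigma K\eta+O(Ls^{-3/2}),
\]
so part (ii) applies with $\ell=\Delta\zeta$. Parts (i) and (iii) cover the other values of $\zeta$. Hence $\max\{W(\zeta,t),0\}$ is a subsolution for $\sigma=1$, and $\min\{W(\zeta,t),1\}$ is a supersolution for $\sigma=-1$. They are ordered at $t=0$.

Let $u_0$ be the initial value of the subsolution. Then $u$ spreads, and $d=X(t)+O(1)$ on $\{u=\frac12\}$. Integrating the equation for $X$ gives
\[
ct=X+\frac2c\sqrt X+\frac1{c^2}\log X+O(1).
\]
On the other hand, the Liouville-Green asymptotics for \eqref{ode} give $\phi\asymp d^{-1/(8\lambda)}e^{-\lambda d}$. Since $\lambda=c/2$,
\[
\rho=d+\frac2c\sqrt d+\frac1{2c^2}\log d+O(1).
\]
Subtracting the two expansions proves the claim.
\end{proof}

\end{document}
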